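\documentclass[journal,10pt]{IEEEtran}

\usepackage{cite}
\usepackage[cmex10]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\FF}{{\mathbb F}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\AG}{\mathrm{AG}}
\newcommand{\PG}{\mathrm{PG}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{The existence of caps with exponent close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract} \boldmath
We find the upper limit of the exponent of caps over large finite fields. For every $\varepsilon>0$, there is a set of primes $p$ of positive density such that $\AG(n,p)$ contains $p^{(1-\varepsilon)n}$ points, no three collinear, for all large $n$; the previously known exponents tend to $2/3$ as $p$ grows. For the same primes, the redundancy of long linear codes of distance $4$ and $5$ can be made arbitrarily close, in ratio, to the Hamming bound.
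\end{abstract}

\section{Introduction}
A cap is a set of points of an affine or projective space over $\FF_q$ no three of which are collinear. Finding the largest caps is the classical packing problem of finite geometry, see, e.g., the survey \cite{BE:survey}. The points of a projective cap are the columns of a check matrix of a linear code of distance at least $4$, so the same problem asks for the minimum redundancy of such codes. For a fixed $q$ and growing $n$, the largest caps in $\AG(n,q)$ and in $\PG(n,q)$ have $q^{(\mu(q)+o(1))n}$ points, where the constant $\mu(q)$ is called the cap exponent. It is not known for any $q>2$. For large $q$, the known lower bounds on $\mu(q)$ tend to $2/3$, the value given by a construction of 1947, while the known upper bounds tend to $1$.

In this paper, we show that the trivial upper bound $1$ is the correct upper limit:
$$\limsup_{p\to\infty}\mu(p)=1,$$
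where $p$ runs over the primes. Namely, for every $\varepsilon>0$ we find a set of primes $p$ of positive density such that $\mu(p^k)>1-\varepsilon$ for all odd $k$. To our knowledge, an exponent as large as $3/4$ was not previously known for any $q>2$. The lower limit of $\mu(p)$ is not determined here.

The problem considered is a part of the general question on the minimum redundancy of $q$-ary codes of fixed distance $d$ and growing length $N$. We mention the known results, measuring the redundancy by the coefficient at $\log_q N$. By the Hamming bound, this coefficient is at least $\lfloor (d-1)/2\rfloor$. The bound is attained by linear codes if $q=2$, if $d=3$, and if $d=5$ and $q\in\{3,4\}$, see the review in \cite{YD}. Over large fields, the best known linear codes have coefficient about $3/2$ for $d=4$ \cite{EB:rec}, $7/3$ for $d=5$ and $3$ for $d=6$ \cite{Dumer}, and $d-3+1/(d-2)$ for larger $d$ \cite{YD}. Recently, Yekhanin \cite{Yekhanin} used lifts to the real numbers to construct nonlinear codes that attain the Hamming coefficient for $d=4$ and $d=5$ over every alphabet. Our caps give linear codes with coefficient less than $d-3+\varepsilon$, over suitable fields, for every $d\ge4$. For $d=4$ and $d=5$, this is within $\varepsilon$ of the Hamming bound.

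The history of lower bounds on $\mu(q)$ starts with the elliptic quadric of Bose \cite{Bose}, whose affine part is a cap of size $q^2$ in $\AG(3,q)$; its Cartesian powers give $\mu(q)\ge2/3$. Edel and Bierbrauer \cite{EB:rec,Edel} found a cap of size $q^4+q^2-1$ in $\AG(6,q)$, which improves this bound by a quantity vanishing as $q\to\infty$. Better results are known for some small fields. In particular, $\mu(3)>0.730$ \cite{Lu}. Elsholtz and Lipnik \cite{EL} used digit sets in the manner of Salem and Spencer \cite{SS} to improve the bound for $p=11,17,23,29,41$, with $\mu(23)>0.700$, and asked for improvements valid for many primes. In the opposite direction, Ellenberg and Gijswijt \cite{EG}, developing the method of \cite{CLP}, proved that $\mu(q)<1$ for $q>2$.

\section{Definitions}

Throughout, $q\ge3$ is a power of a prime $p$, and the points of $\AG(n,q)$ are the words of $\FF_q^n$. The elements of $\Lambda_q=\FF_q\setminus\{0,1\}$ will be called \emph{ratios}. For a ratio $\lambda$, a \emph{$\lambda$-triple} is a triple $(\bar x,\bar y,\bar z)$ of words such that
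$$\bar x\ne\bar y\quad\mbox{and}\quad \bar z=(1-\lambda)\bar x+\lambda\bar y.$$
The points of a $\lambda$-triple are distinct and collinear, and every ordered triple of distinct collinear points is a $\lambda$-triple for some $\lambda$. For $E\subseteq\Lambda_q$, a set of words is \emph{$E$-free} if it contains no $\lambda$-triple with $\lambda\in E$. So, the affine caps are exactly the $\Lambda_q$-free sets. The maximum size of an $E$-free set in $\FF_q^n$ is denoted by $M(n,E)$.

Suppose that the coordinates are split into blocks. Then, in each block, the subwords of a $\lambda$-triple either are all equal or form a $\lambda$-triple. In the second case we call the block \emph{active}; at least one block is active. It follows that the Cartesian product of $E$-free sets is $E$-free, and by Fekete's lemma we can define
$$\mu(q,E)=\lim_{n\to\infty}\frac{\log_q M(n,E)}{n}=\sup_{n\ge1}\frac{\log_q M(n,E)}{n}.$$
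The \emph{cap exponent} is $\mu(q)=\mu(q,\Lambda_q)$. The projective caps have the same exponent, because $\PG(n,q)$ contains $\AG(n,q)$ and is the union of $n+1$ affine spaces of dimension at most $n$.

We say that $\lambda\in\FF_q$ is a root of a polynomial $f\in\ZZ[X]$ if it is a root of the reduction of $f$ modulo $p$. By an \emph{irreducible} polynomial, we mean a nonconstant polynomial irreducible in $\ZZ[X]$; its coefficients have no common divisor. Ring homomorphisms map $1$ to $1$ and act on words coordinatewise.

Finally, let $r(q,N,d)$ be the minimum redundancy (the length minus the dimension) of a linear code over $\FF_q$ of length $N$ and distance at least $d$. We put
$$\kappa(q,d)=\limsup_{N\to\infty}\frac{r(q,N,d)}{\log_q N}.$$

\section{Construction}

The approach is to deal with one ratio at a time. For a single ratio $\lambda$, we use the idea of Behrend \cite{Behrend} that a Euclidean sphere contains no three collinear points. We represent $\lambda$ as the image of a real number $\theta$ under a ring homomorphism $\ZZ[\theta]\to\FF_q$ and map a large subset of a sphere to $\FF_q^n$. If $\lambda$ satisfies no small polynomial equation, then $\theta$ is taken transcendental. Otherwise, $\theta$ has to be a real root of such an equation, and we choose $p$ so that the small equations without real roots have no solutions in $\FF_q$.

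It remains to avoid all $q-2$ ratios at once. Intersecting the sets constructed for different ratios would add up their redundancies, which is far too expensive. Instead, we use a concatenation in which the checks for different ratios are shifted against each other and added together; then only the largest of the redundancies is paid. Results of a similar form, stating that finitely many constraints cost asymptotically no more than the worst of them, are known for graph capacities \cite{GKV} and zero-error source coding \cite{Simonyi}. We begin with this step.

\subsection{Combining the ratios}

\begin{lemma}\label{l:color}
If $\delta>1-\mu(q,E)$, then for all sufficiently large $n$ the words of $\FF_q^n$ can be colored with at most $q^{\delta n}$ colors so that every color class is $E$-free.
\end{lemma}
\begin{proof}
Let $A$ be an $E$-free set of size $M(n,E)$, and let $K=\lceil q^n|A|^{-1}n\ln q\rceil$. The expected number of words not covered by $K$ independent uniformly random translates of $A$ is
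$$q^n(1-|A|q^{-n})^K<q^ne^{-K|A|q^{-n}}\le1.$$
Hence, some $K$ translates cover $\FF_q^n$. Each of them is $E$-free, and we color a word by the number of the first translate containing it. Since $K=q^{(1-\mu(q,E)+o(1))n}$, the statement follows.
\end{proof}

\begin{lemma}\label{l:chain}
For any $E_1,E_2\subseteq\Lambda_q$,
$$\mu(q,E_1\cup E_2)=\min\{\mu(q,E_1),\mu(q,E_2)\}.$$
\end{lemma}
\begin{proof}
The inequality ``$\le$'' is trivial. To prove the other one, take any $\delta$ larger than both $1-\mu(q,E_1)$ and $1-\mu(q,E_2)$. By Lemma~\ref{l:color}, for some $n$ and $K=\lfloor q^{\delta n}\rfloor$ there are two maps $c_1,c_2:\FF_q^n\to\ZZ_K$ whose fibers are $E_1$-free and $E_2$-free, respectively.

For a word $\bar x=(\bar x_1,\ldots,\bar x_t)$ consisting of $t$ blocks of length $n$, define the checks $s_1(\bar x),\ldots,s_{t+1}(\bar x)\in\ZZ_K$ by
\begin{IEEEeqnarray*}{rCl}
s_1(\bar x)&=&c_1(\bar x_1),\\
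s_j(\bar x)&=&c_1(\bar x_j)+c_2(\bar x_{j-1}),\qquad 2\le j\le t,\\
s_{t+1}(\bar x)&=&c_2(\bar x_t).
\end{IEEEeqnarray*}
We state that the words with prescribed values of all checks form an $(E_1\cup E_2)$-free set. Assume that three such words form a $\lambda$-triple $(\bar x,\bar y,\bar z)$.
\begin{itemize}
\item[(i)] \emph{If $\lambda\in E_1$, consider the first active block $j$.} The three words coincide in the block $j-1$ (if $j>1$), so the check $s_j$ gives $c_1(\bar x_j)=c_1(\bar y_j)=c_1(\bar z_j)$. This contradicts the choice of $c_1$.
\item[(ii)] \emph{If $\lambda\in E_2$, consider the last active block $j$.} The three words coincide in the block $j+1$ (if $j<t$), so the check $s_{j+1}$ gives $c_2(\bar x_j)=c_2(\bar y_j)=c_2(\bar z_j)$. This contradicts the choice of $c_2$.
\end{itemize}
Some values of the checks are shared by at least $q^{nt}/K^{t+1}$ words. Therefore, $\mu(q,E_1\cup E_2)\ge1-\delta(t+1)/t$. It remains to let $t\to\infty$ and then let $\delta$ decrease to the larger of $1-\mu(q,E_1)$ and $1-\mu(q,E_2)$.
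\end{proof}

\subsection{Sets avoiding one ratio}

The next lemma transfers a sphere from a real space to a finite one.

\begin{lemma}\label{l:lift}
Let $\theta\in\RR$, and let $\pi:\ZZ[\theta]\to\FF_q$ be a ring homomorphism such that $\lambda=\pi(\theta)$ is a ratio. Let $B$ be a finite subset of $\ZZ[\theta]$ with $|B|\ge2$. Denote
$$D=\{z-(1-\theta)x-\theta y:\ x,y,z\in B\}.$$
If $\pi(w)\ne0$ for every nonzero $w$ from $D$, then
$$\mu(q,\{\lambda\})\ge\frac{\log|B|}{\log|D|}.$$
\end{lemma}
\begin{proof}
We note that $B-B\subseteq D$; in particular, $0\in D$ and $|D|\ge2$. Moreover, $\theta\notin\{0,1\}$ because $\lambda\notin\{0,1\}$.

Take a positive integer $m$ and put $n=\lceil m\log_q|D|\rceil$. For every nonzero $\bar w$ from $D^m$, the word $\pi(\bar w)\in\FF_q^m$ is nonzero. So, a uniformly random $n\times m$ matrix over $\FF_q$ maps it to $\bar0$ with probability $q^{-n}$. There are fewer than $q^n$ such words $\bar w$; hence, as in the Varshamov bound, there is a matrix $L$ such that $L\pi(\bar w)\ne\bar0$ for all of them.

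Define $\phi:B^m\to\FF_q^n$ by $\phi(\bar x)=L\pi(\bar x)$. For $\bar x,\bar y,\bar z\in B^m$, the word $\bar w=\bar z-(1-\theta)\bar x-\theta\bar y$ belongs to $D^m$, and
$$L\pi(\bar w)=\phi(\bar z)-(1-\lambda)\phi(\bar x)-\lambda\phi(\bar y).$$
Consequently,
\begin{equation}\label{eq:lift}
\begin{array}{l}
\phi(\bar z)=(1-\lambda)\phi(\bar x)+\lambda\phi(\bar y)\\[1mm]
\qquad\mbox{implies}\quad \bar z=(1-\theta)\bar x+\theta\bar y.
\end{array}
\end{equation}
With $\bar x=\bar y$, this shows that $\phi$ is injective.

The Euclidean norm of a word of $B^m\subset\RR^m$ depends only on the number of occurrences of each element of $B$. So, there is a set $S\subseteq B^m$ of at least $|B|^m/(m+1)^{|B|}$ words of the same norm. Assume that $\bar x,\bar y,\bar z\in S$ are mapped by $\phi$ to a $\lambda$-triple. By \eqref{eq:lift}, we have $\bar z=(1-\theta)\bar x+\theta\bar y$, and so
$$0=(1-\theta)\|\bar x\|^2+\theta\|\bar y\|^2-\|\bar z\|^2=\theta(1-\theta)\|\bar x-\bar y\|^2.$$
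It follows that $\bar x=\bar y$, a contradiction. Thus, $\phi(S)$ is $\{\lambda\}$-free, and
$$\mu(q,\{\lambda\})\ge\frac{m\log_q|B|-|B|\log_q(m+1)}{\lceil m\log_q|D|\rceil}.$$
Letting $m\to\infty$ completes the proof.
\end{proof}

We will apply Lemma~\ref{l:lift} in two ways. For a positive integer $a$, denote by $\mathcal F_a$ the finite set of all nonzero polynomials from $\ZZ[X]$ of degree at most $a$ whose coefficients are less than $2\cdot4^a$ in absolute value.

\begin{lemma}\label{l:generic}
If a ratio $\lambda$ is not a root of any polynomial from $\mathcal F_a$, then
$$\mu(q,\{\lambda\})\ge\Big(\frac a{a+1}\Big)^2.$$
\end{lemma}
\begin{proof}
Let $\theta$ be a real transcendental number. The rule $\pi(f(\theta))=f(\lambda)$, $f\in\ZZ[X]$, defines a ring homomorphism $\ZZ[\theta]\to\FF_q$. Put
$$B=\Big\{\sum_{i=0}^{a-1}b_i\theta^i:\ b_i\in\{0,1,\ldots,4^a-1\}\Big\}.$$
Every element of the corresponding set $D$ has the form $(z-x)-\theta(y-x)$ with $x,y,z\in B$. So, every nonzero element of $D$ equals $f(\theta)$ for some $f$ from $\mathcal F_a$, and its image $f(\lambda)$ is nonzero by the hypothesis. Since $|B|=4^{a^2}$ and $|D|\le|\mathcal F_a|+1\le4^{(a+1)^2}$, the statement follows from Lemma~\ref{l:lift}.
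\end{proof}

\begin{lemma}\label{l:real}
Let $g$ be an irreducible polynomial that has a real root, and let $\varepsilon>0$. There is a number $p_0(g,\varepsilon)$ with the following property: if the characteristic of $\FF_q$ exceeds $p_0(g,\varepsilon)$ and a ratio $\lambda\in\Lambda_q$ is a root of $g$, then $\mu(q,\{\lambda\})>1-\varepsilon$.
\end{lemma}
\begin{proof}
Let $g=g_0+g_1X+\cdots+g_sX^s$, $g_s\ne0$, let $h=\max_i|g_i|$, and let $\theta$ be a real root of $g$. Choose an integer $H\ge2$ such that $\log H/\log(8hH)>1-\varepsilon$, and put
$$B=\Big\{\sum_{i=0}^{s-1}b_i\theta^i:\ b_i\in\{0,1,\ldots,H-1\}\Big\}.$$
As $1,\theta,\ldots,\theta^{s-1}$ are linearly independent over $\QQ$, we have $|B|=H^s$. Every element of the corresponding set $D$ can be written as $w=\sum_{i=0}^sw_i\theta^i$, where the $w_i$ are integers and $|w_i|<2H$. From $g(\theta)=0$, we get
$$g_sw=\sum_{i=0}^{s-1}(g_sw_i-g_iw_s)\theta^i,$$
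where the coefficients are integers less than $4hH$ in absolute value. Hence, $|D|\le(8hH)^s$, and $\log|B|/\log|D|>1-\varepsilon$.

Since $\QQ[\theta]$ is a field, for every nonzero $w$ from $D$ there is $w'\in\ZZ[\theta]$ such that $ww'$ is a positive integer. Fix one such $w'$ for each $w$, and let $p_0(g,\varepsilon)$ be the largest of these finitely many integers. It does not depend on $q$ or $\lambda$.

Now let $q$ and $\lambda$ be as in the statement. By Gauss's lemma, every polynomial from $\ZZ[X]$ vanishing at $\theta$ is a multiple of $g$ in $\ZZ[X]$, and so it vanishes at $\lambda$. Therefore, $\pi(f(\theta))=f(\lambda)$ is a well-defined ring homomorphism $\ZZ[\theta]\to\FF_q$. For a nonzero $w$ from $D$, the positive integer $ww'$ is less than $p$, so $\pi(w)\pi(w')\ne0$. Thus, Lemma~\ref{l:lift} is applicable.
\end{proof}

\subsection{The choice of the field}

The ratios not covered by Lemmas~\ref{l:generic} and~\ref{l:real} are roots of polynomials that have no real roots. We exclude them by taking a prime whose Frobenius automorphism is the complex conjugation. This is a standard application of the Chebotarev density theorem (see, e.g., \cite{SL}), which we use in the following form. Let $F$ be a finite Galois extension of $\QQ$ with ring of integers $\mathcal O$, and let $\sigma$ be an automorphism of $F$. Then there is a set of primes $p$ of positive density such that, for some prime ideal $\mathfrak P$ of $\mathcal O$ containing $p$, we have $\sigma(\mathfrak P)=\mathfrak P$ and $\sigma(\alpha)\equiv\alpha^p\pmod{\mathfrak P}$ for all $\alpha\in\mathcal O$.

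\begin{lemma}\label{l:primes}
Let $\mathcal G$ be a finite set of irreducible polynomials without real roots. There is a set of primes $p$ of positive density such that, for every odd $k$, no polynomial from $\mathcal G$ has a root in $\FF_{p^k}$.
\end{lemma}
\begin{proof}
Let $F\subset\mathbb C$ be the field generated by all roots of the polynomials from $\mathcal G$, and let $\sigma$ be the restriction of the complex conjugation to $F$. Take the primes given by the Chebotarev theorem, except the finitely many that divide the leading coefficient or the discriminant of a polynomial from $\mathcal G$. Let $p$ be such a prime, with the corresponding ideal $\mathfrak P$, and let $g\in\mathcal G$.

The complex roots of $g$ are integral at $\mathfrak P$. Their residues modulo $\mathfrak P$ are distinct and are all the roots of $g$ in the algebraic closure of $\FF_p$. The map $x\mapsto x^p$ permutes these residues in the same way as $\sigma$ permutes the complex roots. As $g$ has no real roots, this permutation is an involution without fixed points. For odd $k$, the map $x\mapsto x^{p^k}$ induces the same permutation. So, no root of $g$ lies in $\FF_{p^k}$.
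\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{th:main}
For every $\varepsilon>0$, there are a number $p_0$ and a finite set $\mathcal G$ of irreducible polynomials without real roots such that the following statements hold.
\begin{itemize}
\item[\rm(a)] If the characteristic of $\FF_q$ exceeds $p_0$ and $E$ is the set of all ratios that are not roots of polynomials from $\mathcal G$, then $\mu(q,E)>1-\varepsilon$.
\item[\rm(b)] There is a set of primes $p$ of positive density such that $\mu(p^k)>1-\varepsilon$ for every odd $k$.
\end{itemize}
\end{theorem}
\begin{proof}
Choose $a$ such that $(a/(a+1))^2>1-\varepsilon$. Consider all irreducible factors of the polynomials from $\mathcal F_a$; there are finitely many of them. Let $\mathcal G$ consist of the factors that have no real roots, and let $\mathcal G'$ consist of the others. Let $p_0$ be the maximum of $2\cdot4^a$ and the numbers $p_0(g,\varepsilon)$, $g\in\mathcal G'$, from Lemma~\ref{l:real}.

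(a). Take $\lambda\in E$. If $\lambda$ is not a root of any polynomial from $\mathcal F_a$, then $\mu(q,\{\lambda\})>1-\varepsilon$ by Lemma~\ref{l:generic}. Otherwise, $f(\lambda)=0$ for some $f\in\mathcal F_a$. The polynomial $f$ is the product of irreducible polynomials and a nonzero integer less than $2\cdot4^a$ in absolute value. This integer is not divisible by $p$; so, $\lambda$ is a root of an irreducible factor $g$ of $f$. By the definition of $E$, we have $g\in\mathcal G'$, and $\mu(q,\{\lambda\})>1-\varepsilon$ by Lemma~\ref{l:real}.

If $E$ is empty, there is nothing to prove. Otherwise, repeated application of Lemma~\ref{l:chain} gives
$$\mu(q,E)=\min_{\lambda\in E}\mu(q,\{\lambda\})>1-\varepsilon.$$

(b). Take the primes larger than $p_0$ from the set given by Lemma~\ref{l:primes} for $\mathcal G$. For such a prime $p$ and $q=p^k$ with odd $k$, the set $E$ from (a) is the whole of $\Lambda_q$.
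\end{proof}

So, over every field of sufficiently large characteristic, all but a bounded number of ratios can be avoided with exponent $1-\varepsilon$, and over the fields from (b) no ratio is left.

\begin{corollary}\label{c:limsup}
The upper limit of $\mu(p)$ over the primes $p$ equals $1$, both for affine and for projective caps.
\end{corollary}
\begin{proof}
A set of primes of positive density is infinite, and $\mu(p)\le1$ for all $p$.
\end{proof}

To pass to codes, we use the following result of Yekhanin and Dumer \cite[Theorem~4]{YD}. Let $d\ge4$, let the characteristic of $\FF_q$ exceed $d$, and let $m>(d-3)!$ be a prime. If distinct elements $x_1,\ldots,x_{d-1}$ of $\FF_{q^m}$ and nonzero elements $\xi_1,\ldots,\xi_{d-1}$ of $\FF_q$ satisfy
$$\sum_{i=1}^{d-1}\xi_ix_i^j=0,\qquad j=0,1,\ldots,d-3,$$
then $x_1,\ldots,x_{d-1}$ lie on one affine line over $\FF_q$. In \cite{YD}, such collinear configurations are excluded by an additional check. We exclude them by puncturing the set of locators to a cap.

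\begin{corollary}\label{c:codes}
For every $d\ge4$ and $\eta>0$, there is a set of primes $p$ of positive density such that
$$\kappa(q,d)<d-3+\eta$$
for all $q=p^k$ with odd $k$. In particular, there is a set of primes of positive density for which
$$1\le\kappa(q,4)<1+\eta\quad\mbox{and}\quad 2\le\kappa(q,5)<2+\eta.$$
\end{corollary}
\begin{proof}
Choose $\varepsilon\in(0,1)$ such that $(d-3)/(1-\varepsilon)<d-3+\eta$, and take the primes $p>d$ from Theorem~\ref{th:main}(b). For a large $N$, let $m$ be the smallest prime not less than $(\log_qN)/(1-\varepsilon)$. By the prime number theorem, $m=(1+o(1))(\log_qN)/(1-\varepsilon)$. Since $\mu(q)>1-\varepsilon$, the space $\FF_{q^m}\cong\FF_q^m$ contains a cap $A$ of size $N$.

Consider the linear code over $\FF_q$ whose check matrix has the columns
$$(1,x,x^2,\ldots,x^{d-3})^{\mathrm T},\qquad x\in A,$$
each entry except the first being expanded in a basis of $\FF_{q^m}$ over $\FF_q$. Its redundancy is at most $1+(d-3)m$. Any $d-2$ columns are independent, as they form a Vandermonde matrix. A codeword of weight $d-1$ would give $d-1\ge3$ collinear points of $A$, by the result quoted above. So, the distance is at least $d$, and $\kappa(q,d)\le(d-3)/(1-\varepsilon)$.

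The primes chosen for $d=5$ serve for $d=4$ as well, and the lower bounds on $\kappa(q,4)$ and $\kappa(q,5)$ are the Hamming bound.
\end{proof}

\section{Concluding remarks}

We end with some comments on the limits of the result.

\begin{remark}[the field must depend on $\varepsilon$]
For an odd prime $p$, a cap in $\FF_{p^k}^n$ is a subset of $\FF_p^{kn}$ without three-term arithmetic progressions. By \cite{EG}, such a set has $O(\gamma^{kn})$ elements for some $\gamma=\gamma(p)<p$. So, $\mu(p^k)$ is bounded away from $1$ uniformly in $k$, and the characteristic in Theorem~\ref{th:main} necessarily grows as $\varepsilon\to0$. For the same reason, $\eta$ cannot be removed from Corollary~\ref{c:codes} for $d=4$, in contrast to the nonlinear case \cite{Yekhanin}.
\end{remark}

\begin{remark}[the remaining primes]
If $a\ge2$, then the set $\mathcal G$ contains $X^2+1$, so the primes we use are congruent to $3$ modulo $4$. Removing this restriction would solve another open problem. Indeed, let $p\equiv1\pmod4$, and let $\varpi$ be a Gaussian prime of norm $p$. Under the isomorphism $\ZZ[i]/(\varpi)\cong\FF_p$, the image of $i$ is a ratio $\lambda$. Represent the elements of $\FF_p$ by Gaussian integers of absolute value at most $\sqrt p$. Read each word of a cap $A\subset\FF_p^n$ as the digits of a Gaussian integer in the base $b=\lfloor4\sqrt p\rfloor+1$. The base is so large that this map is injective and the equation $z-x=i(y-x)$ can hold for three of the resulting numbers only if it holds in every digit. As $A$ has no $\lambda$-triples, this forces $x=y=z$.

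We get $|A|$ points without isosceles right triangles in a square grid of side $O(b^n)$. So, if $\mu(p)\to1$ along some sequence of primes congruent to $1$ modulo $4$, then the $N\times N$ grid has subsets of size $N^{2-o(1)}$ without such triangles. The best exponent we know of in that problem is $2\log_53=1.365\ldots$ \cite{Korsky}, see also \cite{KS}. Whether $\mu(p)\to1$ along all primes remains open. By Theorem~\ref{th:main}(a), the only possible obstruction comes from algebraic numbers with no real conjugate.
\end{remark}

\begin{remark}[the size of the parameters]
The construction is asymptotic in two senses. The primes are subject to a large number of splitting conditions, and for a given prime the dimension grows with every application of Lemma~\ref{l:chain}. We have not tried to optimize either parameter, and the result says nothing new about caps in a fixed small dimension. It would be interesting to know how fast $1-\mu(p)$ can tend to zero; the bound of \cite{EG} only requires it to be at least of order $1/\log p$.
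\end{remark}

\begin{thebibliography}{99}

\bibitem{Behrend}
F.~A. Behrend, ``On sets of integers which contain no three terms in arithmetical progression,'' \emph{Proc. Nat. Acad. Sci. USA}, vol.~32, pp.~331--332, 1946.

\bibitem{BE:survey}
J.~Bierbrauer and Y.~Edel, ``Large caps in projective Galois spaces,'' in \emph{Current Research Topics in Galois Geometry}. New York: Nova Science Publishers.

\bibitem{Bose}
R.~C. Bose, ``Mathematical theory of the symmetrical factorial design,'' \emph{Sankhy\=a}, vol.~8, pp.~107--166, 1947.

\bibitem{CLP}
E.~Croot, V.~F. Lev, and P.~P. Pach, ``Progression-free sets in $\ZZ_4^n$ are exponentially small,'' \emph{Ann. of Math.}, vol.~185, pp.~331--337, 2017.

\bibitem{Dumer}
I.~Dumer, ``Nonbinary double-error-correcting codes designed by means of algebraic varieties,'' \emph{IEEE Trans. Inf. Theory}, vol.~41, pp.~1657--1666, 1995.

\bibitem{Edel}
Y.~Edel, ``Extensions of generalized product caps,'' \emph{Des. Codes Cryptogr.}, vol.~31, pp.~5--14, 2004.

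\bibitem{EB:rec}
Y.~Edel and J.~Bierbrauer, ``Recursive constructions for large caps,'' \emph{Bull. Belg. Math. Soc. Simon Stevin}, vol.~6, pp.~249--258, 1999.

\bibitem{EG}
J.~S. Ellenberg and D.~Gijswijt, ``On large subsets of $\FF_q^n$ with no three-term arithmetic progression,'' \emph{Ann. of Math.}, vol.~185, pp.~339--343, 2017.

\bibitem{EL}
C.~Elsholtz and G.~F. Lipnik, ``Exponentially larger affine and projective caps,'' arXiv:2211.09772, 2022.

\bibitem{GKV}
L.~Gargano, J.~K\"orner, and U.~Vaccaro, ``Capacities: from information theory to extremal set theory,'' \emph{J. Combin. Theory Ser. A}, vol.~68, pp.~296--316, 1994.

\bibitem{KS}
G.~K\'arolyi and J.~Solymosi, ``A Salem--Spencer-type construction for large subsets of integer grids with no isosceles right triangles,'' arXiv:2607.22828, 2026.

\bibitem{Korsky}
S.~Korsky, ``Avoiding isosceles triangles in the integer grid,'' arXiv:2611.35008, 2026.

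\bibitem{Lu}
Z.~Lu, ``A constructive lower bound for the growth constant of ternary cap sets,'' arXiv:2611.30110, 2026.

\bibitem{SS}
R.~Salem and D.~C. Spencer, ``On sets of integers which contain no three terms in arithmetical progression,'' \emph{Proc. Nat. Acad. Sci. USA}, vol.~28, pp.~561--563, 1942.

\bibitem{Simonyi}
G.~Simonyi, ``On Witsenhausen's zero-error rate for multiple sources,'' \emph{IEEE Trans. Inf. Theory}, vol.~49, pp.~3258--3261, 2003.

\bibitem{SL}
P.~Stevenhagen and H.~W. Lenstra, Jr., ``Chebotar\"ev and his density theorem,'' \emph{Math. Intelligencer}, vol.~18, no.~2, pp.~26--37, 1996.

\bibitem{Yekhanin}
S.~Yekhanin, ``Nonlinear fixed-distance codes via real lifts of moment configurations,'' arXiv:2610.19960, 2026.

\bibitem{YD}
S.~Yekhanin and I.~Dumer, ``Long nonbinary codes exceeding the Gilbert--Varshamov bound for any fixed distance,'' \emph{IEEE Trans. Inf. Theory}, vol.~50, pp.~2357--2362, 2004; arXiv:cs/0406039.

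\end{thebibliography}

\end{document}
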